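# Level Constrained Methods for the Held–Karp Relaxation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that approximates the Held–Karp bound for the shortest path metric of an $m$-edge graph within a factor $1+\epsilon$, using $\tilde O(m/\epsilon)$ work and $\tilde O(1/\epsilon)$ depth. The best earlier nearly linear bounds known to us are $\tilde O(m/\epsilon^2)$ sequential time, and $\tilde O(m/\epsilon^4)$ work with $\tilde O(1/\epsilon^4)$ depth. The algorithm resembles the level constrained scheme of Boob, Deng and Lan. It replaces the minimum cut constraint by a surrogate that is exact at the current point, and it raises the required connectivity geometrically. We show that $O(\log(1/\epsilon))$ subproblems suffice and that each is an explicit linear program of nearly linear size. We then solve these programs by an accelerated first-order method. The reduction also applies in the presence of $O(m)$ linear side constraints. For such problems it gives high accuracy solutions in $\tilde O(m^{2.38})$ operations, compared with $\tilde O(m^3)$ for cutting plane methods.

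## 1 Introduction

Let $G=(V,E)$ be a connected undirected loopless multigraph with $n\ge2$ vertices, $m$ edges and costs $c\in\mathbb R^E_+$. Our subject is the linear program

$$
\begin{aligned}
\mathrm{OPT}=\min_{x\in\mathbb R^E_+}\quad & c^\top x\\
\text{s.t.}\quad & \kappa(x):=\min_{C\text{ a cut of }G}\ \sum_{e\in C}x_e\ \ge\ 1 .
\end{aligned}\tag{1.1}
$$

The number $2\,\mathrm{OPT}$ is the Held–Karp bound [12] for the traveling salesman problem in the shortest path metric of $G$, that is, the value of the subtour elimination relaxation [11, 20]. Up to scaling, (1.1) is also the standard relaxation of the $k$-edge-connected spanning multisubgraph problem. It has exponentially many constraints.

Fast approximation schemes for (1.1) are based on multiplicative weights. Plotkin, Shmoys and Tardos [21] obtained the running time $\tilde O(n^4/\epsilon^2)$, and Garg and Khandekar (see [16]) obtained $\tilde O(m^2/\epsilon^2)$. Chekuri and Quanrud [7] reached the nearly linear time $O(m\log^4n/\epsilon^2)$. Koh, Weinstein and Yingchareonthawornchai [17] later gave a parallel algorithm with $\tilde O(m/\epsilon^4)$ work and $\tilde O(1/\epsilon^4)$ depth. At high accuracy, a cutting plane method [14] takes $\tilde O(m^3)$ operations on (1.1). It takes $\tilde O(n^3)$ operations on the $n$-dimensional Lagrangian dual of Held and Karp.

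For explicitly given packing and covering programs, nearly linear time with a factor $1/\epsilon$ has been available for a decade [1, 24]; see [9] for recent work on their oracle complexity. These results do not give the same bound for (1.1). Even the nearly minimum cuts at a single point can number $\Theta(n^2)$, so one cannot afford to list them. To our knowledge, it has remained open whether the Held–Karp bound can be approximated in nearly linear time with a subquadratic dependence on $1/\epsilon$.

We obtain a linear dependence, in both work and depth, with a **L**evel **C**onstrained **C**ut **A**ugmentation (LCCA) method. The argument has three parts.

First, we raise the connectivity level by a factor $1.1$ per step until it reaches $1$. A step has to attend only to the cuts that are within this factor of the current minimum. The increments do not depend on $\epsilon$, and $O(\log(1/\epsilon))$ steps suffice (Theorem 1).

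Second, we write each subproblem as a linear program with $\tilde O(m)$ nonzeros. Every cut inequality of the subproblem follows from polylogarithmically many of its rows, so small violations remain small (Proposition 4). A general interior point method then solves (1.1), even with side constraints, in $\tilde O(m^{2.38})$ operations (Theorem 2).

Third, we solve the subproblem in $\tilde O(1/\epsilon)$ first-order iterations. The program has short rows, whose violation we measure in the $\ell_\infty$ norm. It also has long rows, whose violation can be repaired at a known price and is measured in a weighted $\ell_1$ norm. One method handles both kinds (Theorem 3), and this yields the main result (Theorem 4).

| Algorithm | Work | Depth | Side constraints |
|---|---|---|---|
| Garg–Khandekar [16] | $\tilde O(m^2/\epsilon^2)$ | – | no |
| Chekuri–Quanrud [7] | $\tilde O(m/\epsilon^2)$ | – | no |
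| Koh et al. [17] | $\tilde O(m/\epsilon^4)$ | $\tilde O(1/\epsilon^4)$ | uniform upper bounds |
| Cutting plane [14], Lagrangian dual | $\tilde O(n^3)$ | – | no |
| Cutting plane [14], primal | $\tilde O(m^3)$ | – | $O(m)$ linear |
| **LCCA, first-order** | $\tilde O(m/\epsilon)$ | $\tilde O(1/\epsilon)$ | no |
| **LCCA, interior point** | $\tilde O(m^{2.38})$ | – | $O(m)$ linear |

*Table 1: Cost of solving (1.1) to accuracy $\epsilon$. The notation $\tilde O$ hides powers of $\log(m/\epsilon)$.*

**Comparison with the level constrained proximal gradient method.** The outer scheme shares its use of increasing levels with that of Boob, Deng and Lan [4], who study composite, possibly nonconvex, function constraints. They replace each constraint by a simple conservative surrogate that is exact at the current iterate, and they move its level to the target in controlled increments. Their surrogate is quadratic, and their increments loosen the constraint to provide Slater points. Our surrogate is polyhedral, and our increments tighten the constraint by as much as the surrogate can certify. After rescaling, our update averages a feasible point with a solution of a relaxation, which also resembles the in-out separation scheme of Ben-Ameur and Neto [2].

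**Comparison with multiplicative weights.** Both [7] and [17] work in epochs and use Karger's tree packings [15] to locate the nearly minimum cuts of an epoch. We take this device from them. Their epochs raise the minimum cut by a factor $1+\epsilon$, whereas ours raise it by a constant factor and optimize over the whole family of cuts at once. The interval description in Section 4 is familiar from minimum cut algorithms [3, 15]. Turning a separation algorithm into an extended formulation is an idea of Martin [19].

**Comparison with area convexity.** Our first-order method builds on Sherman's area convexity [22], with the entropic regularizer of Boob, Sawlani and Wang [5]. Jambulapati and Tian [13] showed that accurate inner solves can be avoided in this framework. The bounds in these papers grow with the largest $\ell_1$ norm of a constraint row, which can be of order $m$ here. We avoid this by choosing, for each bilinear term separately, which of its two variables pays for it. The extrapolation step is that of Malitsky and Tam [18].

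**Outline.** Section 2 fixes notation and states the results we quote. Section 3 analyzes LCCA, and Section 4 formulates its subproblem. Section 5 gives the two subproblem solvers and the overall complexities. One technical lemma is proved in Appendix A.

## 2 Notations and assumptions

**Notations.** We write $[n]=\{1,\dots,n\}$ and $h=\lceil\log_2n\rceil$. For $F\subseteq E$, let $\mathbf 1_F$ be its indicator vector and let $x(F)=\sum_{e\in F}x_e$. A *cut* is the set of edges leaving a nonempty proper subset of $V$. Trees are identified with their edge sets, so $\kappa(\mathbf 1_T)=1$ for every spanning tree $T$. Vector inequalities hold coordinatewise, and $\epsilon\in(0,1]$.

**Assumption 1 (Model).** Arithmetic operations, comparisons, $\exp$ and $\ln$ on real numbers have unit cost. Work is the total number of operations, and depth is the length of the longest chain of dependent operations.

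**Definition 1.** A cut $C$ *2-respects* a family $\mathcal T$ of spanning trees if $|C\cap T|\le2$ for some $T\in\mathcal T$. Let $\kappa_{\mathcal T}(x)$ be the minimum of $x(C)$ over these cuts. We say that $\mathcal T$ *covers* $x$ if every cut with $x(C)\le1.1\,\kappa(x)$ 2-respects $\mathcal T$.

Clearly $\kappa_{\mathcal T}\ge\kappa$. Apart from standard parallel routines for sorting, spanning trees and Euler tours, the algorithms use two known results.

**Proposition 1 (Tree packing [15]; parallel version [10]; see also [7, 17]).** *Given $x\in\mathbb R_+^E$ with $\kappa(x)>0$ and $\pi\in(0,1/2]$, a randomized algorithm returns $O(\log(n/\pi))$ spanning trees that cover $x$ with probability at least $1-\pi$. It uses $m\,\mathrm{polylog}(m/\pi)$ work and $\mathrm{polylog}(m/\pi)$ depth.*

We recall why the factor $1.1$ is allowed. Karger's algorithm samples a graph that preserves all cuts within $2\%$, up to scale. In that graph it packs trees of total weight at least $0.45$ times the minimum cut. A $1.1$-minimum cut then contains fewer than $2.56$ edges of an average tree, so it 2-respects at least a fifth of the packing. There are polynomially many such cuts, so logarithmically many random trees suffice. Independent repetition reduces the failure probability to $\pi$.

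**Proposition 2 (Linear programming [8]; deterministic version [6]).** *Consider a feasible program $\min\{\hat c^\top u:\hat Au=\hat b,\ u\ge0\}$ with $N$ variables and data in $[-1,1]$. Suppose that $\hat A$ has full row rank and that $\|u\|_1\le N^{O(1)}$ on the feasible set. For $\delta\in(0,1/2]$, one can find in $O(N^{2.38}\log(N/\delta))$ operations a point $u\ge0$ with $\|\hat Au-\hat b\|_\infty\le\delta$ whose objective exceeds the optimum by at most $\delta$.*

The next lemma normalizes (1.1). Let $T_0$ be a minimum spanning tree. If $c(T_0)=0$, then $\mathbf 1_{T_0}$ is optimal. Otherwise we scale the costs so that $c(T_0)=1$.

**Lemma 1.** *We have $\frac12\le\mathrm{OPT}\le1$. Some optimal solution $x^*$ lies in $[0,1]^E$ and vanishes on all edges with $c_e>1$.*

*Proof.* The upper bound holds because $\mathbf 1_{T_0}$ is feasible. Let $k(t)$ be the number of components of $(V,\{e:c_e\le t\})$, so that $c(T_0)=\int_0^\infty(k(t)-1)\,dt$. If $x$ is feasible and $k(t)\ge2$, summing the cut constraints of the components gives $x(\{e:c_e>t\})\ge k(t)/2$. Integration over $t$ yields $c^\top x\ge c(T_0)/2$.

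If $c_e>1$ and $x_e>0$, replacing $x$ by $x+x_e(\mathbf 1_{T_0}-\mathbf 1_{\{e\}})$ lowers the cost and decreases no cut. Finally, truncating all coordinates at $1$ preserves feasibility. ∎

## 3 A level constrained augmentation method

The outer method uses only convexity of the objective. In this section, $f$ is a convex function on $\mathbb R^E_+$ that attains its minimum $f^*$ over $\{x\ge0:\kappa(x)\ge1\}$, and $T_0$ is any spanning tree.

Given an iterate $x^k$ and a family $\mathcal T_k$ of spanning trees, define the surrogate

$$
\kappa^k(x)=\min\{\kappa_{\mathcal T_k}(x),\ 1.1\,\kappa(x^k)\},\qquad x\ge x^k. \tag{3.1}
$$

To lift it from a level $\eta_k$ to the next level $\eta_{k+1}$, we add to $x^k$ a multiple of an approximate solution of

$$
\min_{y\ge0}\ \{f(y):\ \kappa_{\mathcal T_k}(y)\ge1\}. \tag{3.2}
$$

**Definition 2.** A *$\nu$-solution* of (3.2) is a feasible point $y$ of (3.2) with $f(y)\le f^*+\nu$.

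Such a point exists for every $\nu\ge0$, since (3.2) relaxes the original problem.

> **Algorithm 1: Level constrained cut augmentation (LCCA)**
>
> **Input:** $T_0$, an integer $K\ge1$, and $\nu\ge0$. Set $\eta_k=1.1^{\,k-K}$ and $x^0=\eta_0\mathbf 1_{T_0}$.
>
> **For** $k=0,\dots,K-1$:
> 1. Compute $\mathcal T_k$ by applying Proposition 1 to $x^k$ with $\pi=1/(Kn^2)$.
> 2. Compute a $\nu$-solution $y^k$ of (3.2).
> 3. Set $x^{k+1}=x^k+(\eta_{k+1}-\eta_k)\,y^k$.
>
> **Output:** $x^K$.

**Proposition 3.** *Suppose that $\mathcal T_k$ covers $x^k$ for all $k<K$. Then:*

1. *$\kappa^k(x)\le\kappa(x)$ for all $x\ge x^k$, with equality at $x=x^k$.*
2. *$\kappa(x^k)\ge\eta_k$ for all $k\le K$.*

*Proof.* Part 1). If a cut $C$ 2-respects $\mathcal T_k$, then $x(C)\ge\kappa_{\mathcal T_k}(x)$. Otherwise $x(C)\ge x^k(C)>1.1\,\kappa(x^k)$. This proves the inequality. At $x^k$, both terms in (3.1) are at least $\kappa(x^k)$, so equality holds.

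Part 2). The claim holds for $k=0$. If it holds for $k$, then

$$
\kappa_{\mathcal T_k}(x^{k+1})\ge\kappa(x^k)+(\eta_{k+1}-\eta_k)\,\kappa_{\mathcal T_k}(y^k)\ge\eta_{k+1},
$$

and also $1.1\,\kappa(x^k)\ge\eta_{k+1}$. Thus $\kappa^k(x^{k+1})\ge\eta_{k+1}$, and Part 1 applies. ∎

**Theorem 1.** *With probability at least $1-n^{-2}$, the output of Algorithm 1 satisfies $\kappa(x^K)\ge1$. Moreover,*

$$
f(x^K)-f^*\le1.1^{-K}\big(f(\mathbf 1_{T_0})-f^*\big)+\nu. \tag{3.3}
$$

*Proof.* Since $x^k\ge x^0$, we always have $\kappa(x^k)>0$, and Proposition 1 applies. Each call uses fresh randomness, so all calls succeed with probability at least $1-n^{-2}$. On this event, Proposition 3 gives $\kappa(x^K)\ge\eta_K=1$.

Next,

$$
x^K=\eta_0\mathbf 1_{T_0}+\sum_{k=0}^{K-1}(\eta_{k+1}-\eta_k)\,y^k
$$

is a convex combination. Convexity of $f$ and Definition 2 give (3.3). ∎

**Remark 1.** The points $y^k$ may violate the constraints of (1.1) badly, but every $x^k/\eta_k$ is feasible. The subproblem errors are averaged, so they do not accumulate with $K$.

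## 4 A compact formulation of the subproblem

A single tree contributes $\binom n2$ constraints to (3.2), each with up to $m$ terms. We replace them by a system of nearly linear size.

**Proposition 4.** *Given a family $\mathcal T$ of spanning trees, one can construct nonempty edge sets $(E_b)_{b\in\mathcal B}$ and a linear system $Mz\le d$ in variables $z=(v,q)$, where $v\in\mathbb R^{\mathcal B}$, with the following properties.*

1. *Each edge lies in at most $r=O(|\mathcal T|h^4)$ of the sets $E_b$. The system has $O(|\mathcal T|mh^5)$ rows and variables, and its data lie in $\{0,\pm1\}$. Each row of $M$ has at most $h+3$ nonzeros, of which at most $h+1$ belong to $v$.*
2. *If $x\ge0$ and $\kappa_{\mathcal T}(x)\ge1$, then some $z$ with entries in $[0,1]$ satisfies $Mz\le d$ and $v_b\le x(E_b)$ for all $b$.*
3. *If $\zeta\ge0$ and a real vector $z$ satisfies $Mz\le d+\zeta\mathbf 1$ and $v_b\le x(E_b)$ for all $b$, then $\kappa_{\mathcal T}(x)\ge1-(h+2)\zeta$.*

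*The construction takes $\tilde O(|\mathcal T|m)$ work and polylogarithmic depth.*

*Proof.* It suffices to treat one tree $T$ and then take the disjoint union of the resulting systems.

*Cuts as pairs of indices.* Root $T$ and number its edges $1,\dots,n-1$ in preorder, visiting a child with the largest subtree first. By the heavy path decomposition [23], the numbers along any tree path form $O(h)$ intervals. For $e\in E$, let $P_e\subseteq[n-1]$ be the set of numbers on the tree path between the ends of $e$. The extra index $n$ lies in no $P_e$. For distinct $i,j\in[n]$, put

$$
C_{ij}=\{e\in E:\ |P_e\cap\{i,j\}|=1\}.
$$

An edge $e$ lies in a cut $C$ exactly when its tree path contains an odd number of edges of $C$. Every nonempty $F\subseteq T$ equals $C\cap T$ for some cut $C$: split the vertices by the parity of the number of $F$-edges on their root paths. Therefore the sets $C_{ij}$ are precisely the cuts with one or two edges in $T$.

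*The sets $E_b$.* Split $[n]$ recursively into halves. This gives a binary tree of *canonical intervals* of depth at most $h$. Each index lies in at most $h+1$ of them, and each interval is a disjoint union of $O(h)$ of them. Hence $P_e$ and $P_e^c=[n]\setminus P_e$ are disjoint unions of $O(h^2)$ canonical intervals.

Taking products partitions $(P_e\times P_e^c)\cup(P_e^c\times P_e)$ into $O(h^4)$ *boxes* $I\times J$ with canonical sides. Let $\mathcal B$ be the set of all boxes that occur, and let $E_b$ be the set of edges whose partition contains $b$. For $i\ne j$, the pair $(i,j)$ lies in exactly one box of $e$ if $e\in C_{ij}$, and in none otherwise. Thus

$$
x(C_{ij})=\sum_{b\in\mathcal B:\ (i,j)\in b}x(E_b). \tag{4.1}
$$

*The system.* For a canonical interval $J$, let $\Pi_J$ be the partition of $[n]$ into intervals obtained by cutting

- at both ends of every $I$ for which $I\times J'\in\mathcal B$ for some $J'\subseteq J$, and
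- on both sides of every $j\in J$.

If $J'\subseteq J$, then $\Pi_J$ refines $\Pi_{J'}$. For each $J$, introduce one variable per class of $\Pi_J$, and let $q_J(i)$ denote the variable of the class containing $i$. Define

$$
\sigma_J(i)=\sum_{I\ni i:\ I\times J\in\mathcal B}v_{I\times J}.
$$

This expression has at most $h+1$ terms and depends only on the class of $i$ in $\Pi_J$. The system $Mz\le d$ consists of one copy of each of the inequalities

$$
\begin{aligned}
1&\le q_{[n]}(i) && (i\in[n]),\\
q_J(i)&\le\sigma_J(i)+q_{J'}(i) && (i\in[n],\ J'\text{ a child of }J),\\
q_{\{j\}}(i)&\le\sigma_{\{j\}}(i) && (i\ne j).
\end{aligned}\tag{4.2}
$$

Part 1). Each box and each index contributes two cut points to at most $h+1$ partitions. Therefore $\sum_J|\Pi_J|=O(h(|\mathcal B|+n))=O(mh^5)$. The inequalities attached to $J$ depend only on the class of $i$ in $\Pi_J$, so there are at most $3|\Pi_J|$ distinct ones. The bounds on the rows can be read from (4.2).

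Part 2). Set $v_b=\min\{1,x(E_b)\}$. By (4.1), for $i\neq j$,

$$
\sum_{J\ni j}\sigma_J(i)=\sum_{b\ni(i,j)}v_b\ge\min\{1,x(C_{ij})\}=1. \tag{4.3}
$$

With an empty minimum read as $+\infty$, set

$$
q_J(i)=\min\Big\{1,\ \min_{j\in J\setminus\{i\}}\ \sum_{J'':\ j\in J''\subseteq J}\sigma_{J''}(i)\Big\}.
$$

This is constant on the classes of $\Pi_J$. Indeed, a class with more than one element is disjoint from $J$, and every $\sigma_{J''}$ with $J''\subseteq J$ is constant on it.

The first line of (4.2) follows from (4.3), and the third is immediate. The second line is clear when $q_{J'}(i)=1$. Otherwise $q_{J'}(i)$ is attained by some $j\in J'\setminus\{i\}$, and the same $j$ gives the required bound on $q_J(i)$.

Part 3). Fix $i\ne j$ and add the inequalities (4.2) for this $i$ along the path from $[n]$ to $\{j\}$. There are at most $h+2$ of them, and the $q$-variables cancel. By (4.1),

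$$
1\le\sum_{b\ni(i,j)}v_b+(h+2)\zeta\le x(C_{ij})+(h+2)\zeta.
$$

*Cost.* Euler tours give the numbering and the heavy paths. Each edge then lists its boxes independently in polylogarithmic time. Sorting produces the sets $E_b$ and the partitions $\Pi_J$. Each row is written from one representative of its class by $O(h)$ binary searches. ∎

## 5 Solving the subproblems

By Proposition 4, the constraint of (3.2) is equivalent to the existence of $z$ with

$$
v_b\le y(E_b)\quad(b\in\mathcal B),\qquad Mz\le d,\qquad 0\le z\le\mathbf 1. \tag{5.1}
$$

Below, $K$ and $|\mathcal T_k|$ are logarithmic in $m/\epsilon$, so (5.1) has $\tilde O(m)$ nonzeros.

### 5.1 High accuracy with an interior point method

Consider the more general program

$$
\mathrm{OPT}_A=\min\{c^\top x:\ Ax\le a,\ \kappa(x)\ge1,\ x\ge0\}. \tag{5.2}
$$

We assume that it is feasible, that $A$ has $O(m)$ rows including the bounds $x\le\mathbf 1$, and that the entries of $A$, $a$ and $c$ lie in $[-1,1]$. After scaling, this form includes (1.1) and the $k$-edge-connected spanning subgraph relaxation, with or without degree bounds. It also includes the asymmetric subtour relaxation, because a circulation has equal weight in the two directions of every cut.

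**Theorem 2.** *In $m^{2.38}\,\mathrm{polylog}(m/\epsilon)$ operations, LCCA returns $x\ge0$ such that, with probability at least $1-n^{-2}$,*

$$
\kappa(x)\ge1,\qquad c^\top x\le\mathrm{OPT}_A+\epsilon,\qquad Ax\le a+\epsilon\mathbf 1.
$$

*Proof.* For the analysis, take $f(x)=\max\{c^\top x-\mathrm{OPT}_A,\ \max_i(Ax-a)_i\}$. Then $f^*=0$ and $f(\mathbf 1_{T_0})\le m+n$. By Theorem 1, it suffices to take $K=\lceil\log_{1.1}(2(m+n)/\epsilon)\rceil$ and to compute $(\epsilon/2)$-solutions.

Minimize $c^\top y$ subject to $y\ge0$, $Ay\le a$ and (5.1). This program has value at most $\mathrm{OPT}_A$. With one slack variable per inequality, it meets the hypotheses of Proposition 2 with $N=\tilde O(m)$. We obtain $\hat y,\hat z\ge0$ with $f(\hat y)\le\delta$ that violate each inequality of (5.1) by at most $\delta$.

Subtract $\delta$ from each $\hat v_b$. Part 3 of Proposition 4 then applies with $\zeta=(h+2)\delta$ and gives $\kappa_{\mathcal T_k}(\hat y)\ge1-(h+2)^2\delta$. Therefore

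$$
y=\hat y+(h+2)^2\delta\,\mathbf 1_{T_0}
$$

is feasible for (3.2), and $f(y)\le n(h+2)^2\delta$. Choose $\delta=\epsilon/(2n(h+2)^2)$. ∎

**Remark 2.** For general side constraints, Theorem 2 improves the cutting plane bound $\tilde O(m^3)$ at every density. For (1.1) alone, it improves the bound $\tilde O(n^3)$ when $m\le n^{1.26}$. Any smaller exponent in Proposition 2 carries over.

### 5.2 A first-order method for bilinear games

Consider a game

$$
\mathcal L(\xi,\mu)=a_1^\top\xi+a_2^\top\mu+\mu^\top H\xi,\qquad p=(\xi,\mu)\in[0,1]^N,
$$

in which $\xi$ minimizes and $\mu$ maximizes. Its operator is $g(p)=(\nabla_\xi\mathcal L,-\nabla_\mu\mathcal L)=g(0)+Sp$, where $S$ is skew-symmetric.

We *charge* every nonzero bilinear term to one of its two variables. Let $W_{ij}$ be the absolute coefficient of $p_ip_j$ if that term is charged to $p_j$, and let $W_{ij}=0$ otherwise. Then $|S_{ij}|=W_{ij}+W_{ji}$. The *load* of variable $j$ is

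$$
\ell_j=\tfrac1N+\sum_iW_{ij}.
$$

For a tolerance $\nu\in(0,1]$, put

$$
U=\|g(0)\|_1+2\|\ell\|_1,\qquad\tau=\frac{\nu}{2U},\qquad\Lambda=\ln\frac1\tau,\qquad Q=[\tau,1]^N.
$$

Since $\|\ell\|_1\ge1$, we have $\Lambda\ge1$. With $\phi(s)=s\ln s-s$, define

$$
w_i(p)=108\Lambda^2\ell_i+\sum_jW_{ij}p_j,\qquad \psi_j(p)=\sum_iW_{ij}\phi(p_i),\qquad R(p)=\sum_iw_i(p)\phi(p_i).
$$

The gradient of $R$ has entries $w_i(p)\ln p_i+\psi_i(p)$. The method evaluates $w$ and $\psi$ one step late, which makes the update explicit.

> **Algorithm 2: Extrapolation with charged weights**
>
> **Input:** an iteration count $\bar t$. Set $p^{-1}=p^0=\tau\mathbf 1$.
>
> **For** $t=0,\dots,\bar t-1$ and all $i$ in parallel, let $\ln p_i^{t+1}$ be the projection onto $[-\Lambda,0]$ of
> $$
> \gamma_i^t=\frac{w_i(p^{t-1})\ln p_i^t+\psi_i(p^{t-1})-\psi_i(p^t)-\Lambda\big(2g_i(p^t)-g_i(p^{t-1})\big)}{w_i(p^t)} .
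> $$
>
> **Output:** $(\bar\xi,\bar\mu)=\frac1{\bar t}\sum_{t=1}^{\bar t}p^t$.

For $u,p,p'\in Q$, define

$$
\theta_i(p,p')=w_i(p')\ln p_i+\psi_i(p')-\Lambda\,(S(p-p'))_i,
$$

$$
D(u;p,p')=R(u)-R(p)-\langle\theta(p,p'),u-p\rangle.
$$

Let $\mathrm{kl}(s,s')=s\ln(s/s')-s+s'$ be the Bregman divergence of $\phi$. We have

$$
R(u)-R(p)=\sum_iw_i(p)(\phi(u_i)-\phi(p_i))+\sum_{i,j}W_{ij}(u_j-p_j)\phi(u_i),
$$

and therefore

$$
\begin{aligned}
D(u;p,p')={}&\sum_iw_i(p)\,\mathrm{kl}(u_i,p_i)+\Lambda\langle S(p-p'),u-p\rangle\\
&+\sum_{i,j}W_{ij}\Big[(p_j-p'_j)(u_i-p_i)\ln p_i+(u_j-p_j)\big(\phi(u_i)-\phi(p'_i)\big)\Big].
\end{aligned}\tag{5.3}
$$

A single value of $D$ may be negative. The following lemma, proved in Appendix A, shows that sums along a sequence are not.

**Lemma 2.** *For any points $p^{-1}=p^0,p^1,\dots,p^{\bar t+1}$ in $Q$, we have $\sum_{t=0}^{\bar t}D(p^{t+1};p^t,p^{t-1})\ge0$.*

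**Theorem 3.** *Let $\rho\ge0$ and $\bar t=\lceil218\Lambda^2(\rho+1)/\nu\rceil$. The output of Algorithm 2 satisfies*

$$
\mathcal L(\bar\xi,\mu)-\mathcal L(\xi,\bar\mu)\le\nu
$$

*simultaneously for all $u=(\xi,\mu)\in[0,1]^N$ with $\langle\ell,u\rangle\le\rho$.*

*Proof.* First let $u\in Q$, and write $\theta^t=\theta(p^t,p^{t-1})$. Substituting the definitions gives

$$
\theta_i^{t+1}-\theta_i^t+\Lambda g_i(p^{t+1})=w_i(p^t)\,(\ln p_i^{t+1}-\gamma_i^t).
$$

The right side is positive only if $p_i^{t+1}=\tau$, and negative only if $p_i^{t+1}=1$. Its product with $p_i^{t+1}-u_i$ is therefore nonpositive. Summing over $i$, we get

$$
\begin{aligned}
\Lambda\langle g(p^{t+1}),p^{t+1}-u\rangle&\le\langle\theta^t-\theta^{t+1},p^{t+1}-u\rangle\\
&=D(u;p^t,p^{t-1})-D(u;p^{t+1},p^t)-D(p^{t+1};p^t,p^{t-1}).
\end{aligned}
$$

Sum over $t=0,\dots,\bar t-1$ and apply Lemma 2 with $p^{\bar t+1}:=u$. This gives

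$$
\Lambda\sum_{t=1}^{\bar t}\langle g(p^t),p^t-u\rangle\le D(u;p^0,p^0).
$$

Take $p=p'=\tau\mathbf 1$ in (5.3). The terms containing $p-p'$ vanish. The remaining part of the double sum is nonpositive, because $\phi$ decreases on $(0,1]$. Also $\mathrm{kl}(u_i,\tau)\le\Lambda u_i\le\Lambda$ and $\tau\sum_{i,j}W_{ij}\le\langle\ell,u\rangle$. Hence

$$
\sum_{t=1}^{\bar t}\langle g(p^t),p^t-u\rangle\le109\Lambda^2\langle\ell,u\rangle\qquad(u\in Q). \tag{5.4}
$$

Now let $u$ be as in the statement, and put $u'_i=\max\{u_i,\tau\}$. Then $\langle\ell,u'\rangle\le\rho+1$. Since $\|g(p^t)\|_1\le U$, we also have $|\langle g(p^t),u'-u\rangle|\le\nu/2$. By bilinearity and (5.4) for $u'$,

$$
\mathcal L(\bar\xi,\mu)-\mathcal L(\xi,\bar\mu)=\frac1{\bar t}\sum_{t=1}^{\bar t}\langle g(p^t),p^t-u\rangle\le\frac{109\Lambda^2(\rho+1)}{\bar t}+\frac\nu2\le\nu.\qquad∎
$$

### 5.3 Complexity for the Held–Karp bound

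We return to (1.1), with $f(x)=c^\top x$ and $T_0$ a minimum spanning tree. Following Lemma 1, we scale so that $c(T_0)=1$ and delete the edges with $c_e>1$.

**Proposition 5.** *For $\nu\in(0,1]$ and polylogarithmic $|\mathcal T_k|$, a $\nu$-solution of (3.2) can be computed deterministically with $\tilde O(m/\nu)$ work and $\tilde O(1/\nu)$ depth.*

*Proof.* Apply Proposition 4 to $\mathcal T_k$. For each $b\in\mathcal B$, let $e_b$ be a cheapest edge of $E_b$, and let $c_b$ be its cost. Consider the game on unit boxes with $\xi=(x,z)$, $\mu=(\beta,\lambda)$ and

$$
\mathcal L(\xi,\mu)=c^\top x+\sum_{b\in\mathcal B}c_b\,\beta_b\,\big(v_b-x(E_b)\big)+(h+2)\,\lambda^\top(Mz-d).
$$

Charge each term $\beta_bx_e$ to $x_e$, each term $\beta_bv_b$ to $v_b$, and each term $\lambda_iz_j$ to $\lambda_i$. Run Algorithm 2 as in Theorem 3, with $\rho=1+2r+(h+3)^2$.

For the output $\bar\xi=(\bar x,\bar z)$, define

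$$
\alpha_b=\max\{0,\bar v_b-\bar x(E_b)\},\qquad \zeta=\max\{0,\max_i(M\bar z-d)_i\},
$$

$$
y=\bar x+\sum_{b\in\mathcal B}\alpha_b\mathbf 1_{\{e_b\}}+(h+2)\zeta\,\mathbf 1_{T_0}.
$$

*Feasibility.* The vector $x'=\bar x+\sum_b\alpha_b\mathbf 1_{\{e_b\}}$ satisfies $\bar v_b\le x'(E_b)$ for every $b$. Part 3 of Proposition 4 gives $\kappa_{\mathcal T_k}(x')\ge1-(h+2)\zeta$. Every cut meets $T_0$, so $\kappa_{\mathcal T_k}(y)\ge1$.

*Cost.* Let $\beta_b=1$ if $\alpha_b>0$, and $\beta_b=0$ otherwise. Let $\lambda$ be the unit vector of a most violated row if $\zeta>0$, and $\lambda=0$ otherwise. For this $\mu=(\beta,\lambda)$ we have $\mathcal L(\bar\xi,\mu)=c^\top y$.

Take $x^*$ from Lemma 1 and the corresponding $z^*$ from Part 2 of Proposition 4. Then $\xi^*=(x^*,z^*)$ satisfies $\mathcal L(\xi^*,\bar\mu)\le\mathrm{OPT}$. Each edge $e$ lies in at most $r$ sets $E_b$, and $c_b\le c_e$ for each of them. Therefore

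$$
\sum_bc_bv_b^*\le\sum_bc_b\,x^*(E_b)\le r\,c^\top x^*\le r.
$$

Consequently $u=(\xi^*,\mu)$ satisfies

$$
\langle\ell,u\rangle\le1+\sum_bc_b\,x^*(E_b)+\sum_bc_bv_b^*+(h+2)(h+3)\le\rho.
$$

Theorem 3 now gives $c^\top y\le\mathrm{OPT}+\nu$.

*Running time.* The game has $\tilde O(m)$ variables and nonzero coefficients, each of absolute value at most $h+2$. Thus $U=\tilde O(m)$, both $\Lambda$ and $\rho$ are polylogarithmic, and $\bar t=\tilde O(1/\nu)$. An iteration consists of products with $S$, $W$ and $W^\top$ and of coordinatewise operations. It takes $\tilde O(m)$ work and logarithmic depth. ∎

**Theorem 4.** *For every $\epsilon\in(0,1]$, LCCA uses $\tilde O(m/\epsilon)$ work and $\tilde O(1/\epsilon)$ depth and returns $x\ge0$ such that, with probability at least $1-n^{-2}$,*

$$
\kappa(x)\ge1,\qquad c^\top x\le(1+\epsilon)\,\mathrm{OPT}.
$$

*In particular, $2c^\top x$ approximates the Held–Karp bound within a factor $1+\epsilon$. The complexity does not depend on the magnitudes of the costs.*

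*Proof.* Run Algorithm 1 with $K=\lceil\log_{1.1}(2/\epsilon)\rceil$ and $\nu=\epsilon/4$. By Theorem 1 and Lemma 1, the output is feasible with the stated probability, and

$$
c^\top x^K-\mathrm{OPT}\le\frac\epsilon2\cdot\frac12+\frac\epsilon4\le\epsilon\,\mathrm{OPT}.
$$

The algorithm computes one minimum spanning tree and makes $K=O(\log(2/\epsilon))$ calls to each of Propositions 1 and 5. ∎

**Remark 3.** We have not optimized the logarithmic factors. The calls to Algorithm 2 cost $O(m\epsilon^{-1}\log^{15}(2m/\epsilon))$ in total, so the sequential gain over [7] appears once $1/\epsilon$ exceeds a fixed power of $\log m$. For example, with unit costs the Held–Karp bound is less than $2n$. Theorem 4 computes it to additive error $1$ in $\tilde O(mn)$ work, whereas the earlier methods in Table 1 give $\tilde O(n^3)$.

## 6 Conclusion

Raising the connectivity level geometrically reduces a linear program with all cut constraints to logarithmically many explicit programs of nearly linear size. For the Held–Karp bound, this gives $\tilde O(m/\epsilon)$ work and $\tilde O(1/\epsilon)$ depth. With general side constraints, it gives high accuracy at the cost of an explicit linear program with $\tilde O(m)$ variables. The first-order result relies on repairing a violated row by buying its cheapest edge, which capacities or flow conservation can prevent. We do not establish the bound $\tilde O(m/\epsilon)$ for the $k$-edge-connected subgraph relaxation or for the asymmetric Held–Karp bound.

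## Appendix A. Proof of Lemma 2

Put $p^{\bar t+2}=p^{\bar t+1}$, and define

$$
\Delta_i^t=|p_i^{t+1}-p_i^t|,\qquad s_i^t=\Big|\sqrt{p_i^{t+1}}-\sqrt{p_i^t}\Big|.
$$

Both vanish for $t=-1$ and $t=\bar t+1$.

For $s,s'\in(0,1]$ we have

$$
\mathrm{kl}(s,s')\ge\tfrac12(s-s')^2\qquad\text{and}\qquad\mathrm{kl}(s,s')\ge(\sqrt s-\sqrt{s'})^2.
$$

The first inequality holds because $\phi''\ge1$ on $(0,1]$. The second follows from $\ln\sqrt{s'/s}\le\sqrt{s'/s}-1$. Since $\ell_j\ge\sum_iW_{ij}$, we obtain

$$
\sum_iw_i(p^t)\,\mathrm{kl}(p_i^{t+1},p_i^t)\ge\sum_{i,j}W_{ij}\Big[108\Lambda^2(s_j^t)^2+\tfrac12p_j^t(\Delta_i^t)^2\Big]. \tag{A.1}
$$

On $[\tau,1]$ we have $|\ln s|\le\Lambda$, so $\phi$ is $\Lambda$-Lipschitz there. Recall also that $|S_{ij}|=W_{ij}+W_{ji}$. The other terms of $D(p^{t+1};p^t,p^{t-1})$ in (5.3) thus have total absolute value at most

$$
\Lambda\sum_{i,j}W_{ij}\big[2\Delta_i^t\Delta_j^{t-1}+\Delta_i^t\Delta_j^t+2\Delta_i^{t-1}\Delta_j^t\big].
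$$

Sum over $t=0,\dots,\bar t$ and shift the index in the last term. The result is at most

$$
\sum_{i,j}W_{ij}\sum_{t=0}^{\bar t}2\Lambda\,\Delta_i^t\big(\Delta_j^{t-1}+\Delta_j^t+\Delta_j^{t+1}\big). \tag{A.2}
$$

Let $\bar s_j^t=s_j^{t-1}+s_j^t+s_j^{t+1}$. The square roots of $p_j^{t-1},\dots,p_j^{t+2}$ are all at most $\sqrt{p_j^t}+\bar s_j^t$. Hence

$$
\Delta_j^{t-1}+\Delta_j^t+\Delta_j^{t+1}\le2\bar s_j^t\Big(\sqrt{p_j^t}+\bar s_j^t\Big).
$$

Using $\Delta_i^t\le1$, $\Lambda\ge1$ and Young's inequality, each inner summand of (A.2) is at most

$$
4\Lambda\bar s_j^t\sqrt{p_j^t}\,\Delta_i^t+4\Lambda(\bar s_j^t)^2\le\tfrac12p_j^t(\Delta_i^t)^2+12\Lambda^2(\bar s_j^t)^2.
$$

Finally, $\sum_{t=0}^{\bar t}(\bar s_j^t)^2\le9\sum_{t=0}^{\bar t}(s_j^t)^2$. So (A.2) is at most the sum over $t$ of the right side of (A.1), which proves the lemma. ∎
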